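\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fa}{\mathfrak{a}}
\newcommand{\Fr}{\mathfrak{r}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\kk}{\Bbbk}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\ha}[1]{\widehat{#1}}
\newcommand{\ti}[1]{\widetilde{#1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

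\begin{document}
\setcounter{section}{-1}

\title{\Large\bf Monoidal categorification of virtual Grothendieck rings \\
by twisted quantum affine algebras \\ in characteristics two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a diagram automorphism of order $p$ of a simply-laced quantum affine algebra, we construct in characteristic $p$ a fixed point functor to modules over the corresponding twisted quantum affine algebra, and show that it produces all the twisted Kirillov-Reshetikhin modules. We prove that in this characteristic the twisted algebras have as their Grothendieck rings the rings of folded characters, or ``virtual Grothendieck rings'', of types $B_n$, $C_n$, $F_4$, $G_2$, and that every cluster monomial of the associated skew-symmetrizable cluster algebras is the class of a simple module.
\end{abstract}

\section{Introduction.}

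Folding by a diagram automorphism is a basic way of passing from simply-laced root systems to the other ones. In the finite-dimensional representation theory of quantum affine algebras, it has led to objects that are called ``virtual'', because no operation on modules is known to underlie them. One instance is the virtual crystals of \cite{OSS}. Naito and Sagaki \cite{NS} realized these, in twisted types, as fixed point sets in tensor products of the crystals of Kirillov-Reshetikhin (KR) modules, assumed to exist and to be perfect. They conjectured that these sets are the crystals of the twisted KR modules (see \cite{O} for nonexceptional types). However, their construction does not make the twisted algebra act on a vector space. A second instance is the ring of folded characters of a non-simply-laced Cartan matrix. It arises from the second classical limit of the deformed $\mathcal{W}$-algebra of \cite{FR1}, and was studied by Frenkel, Hernandez, and Reshetikhin \cite{FHR}. Its quantization is the quantum virtual Grothendieck ring of Kashiwara and Oh \cite{KO}, in which Jang, Lee, and Oh \cite{JLO} found a skew-symmetrizable cluster structure. To our knowledge, no category of modules with this Grothendieck ring has been found. In this paper we show that both constructions come from actual modules, provided that the characteristic of the base field is equal to the order of the automorphism.

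Here are the precise statements. Let $\Fg$ be of type $A_{2n-1}^{(1)}$, $D_{n+1}^{(1)}$, $D_4^{(1)}$, or $E_6^{(1)}$, and let $\omega$ be a diagram automorphism fixing the vertex $0$, of order $p=2,2,3,2$, respectively. The orbit Lie algebra $\ha{\Fg}$ is of type $D_{n+1}^{(2)}$, $A_{2n-1}^{(2)}$, $D_4^{(3)}$, or $E_6^{(2)}$. Removing its vertex $0$ leaves a Cartan matrix $(\ha{a}_{ij})$ of type $B_n$, $C_n$, $G_2$, or $F_4$. We work over an algebraic closure $\kk$ of $\BF_p(q)$, so that $q$ remains generic. The ring of folded characters is
\[
\ha{\CK}=\bigcap_{i}\BZ\bigl[\,Y_{j,a}^{\pm1}\ (j\ne i),\ \ Y_{i,a}(1+A_{i,aq}^{-1})\,\bigr]_{a\in\kk^\times},
\qquad
A_{i,a}=Y_{i,aq}Y_{i,aq^{-1}}\prod_{j\ne i}Y_{j,a}^{\ha{a}_{ji}}.
\]
Our first result (Theorem~\ref{thm:ring}) is that $\ha{\CK}$ is the Grothendieck ring of the rigid monoidal category of finite-dimensional $U_q'(\ha{\Fg})$-modules over $\kk$. Next, let $X$ be a $U_q'(\Fg)$-module over $\kk$ with a compatible action of $\omega$. We show that $U_q'(\ha{\Fg})$ acts on
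\[
\Phi(X)=X^{\omega}/(1+\omega+\cdots+\omega^{p-1})X .
\]
Our second result (Theorem~\ref{thm:KR}) is that $\Phi$ sends the tensor product of KR modules along an $\omega$-orbit to the twisted KR module, reduced modulo $p$. This is a version for modules of the conjecture of Naito and Sagaki, and it needs no assumption on crystal bases. Our main result (Theorem~\ref{thm:main}) concerns the analog $\ha{\CC}^-$ over $\kk$ of the Hernandez-Leclerc category. Its Grothendieck ring is a skew-symmetrizable cluster algebra, and we prove that \emph{every cluster monomial is the class of a simple module}, obtained by applying $\Phi$ to a simple $U_q'(\Fg)$-module. In characteristic zero, the Hernandez-Leclerc categories of all affine types give skew-symmetric cluster algebras \cite{KKOP}, so the choice of characteristic is essential here.

We now indicate what is taken from earlier work. Taking invariants modulo traces (Tate cohomology) is a classical device; it is used in \cite{TV} to realize functoriality modulo $p$. Shoji and Zhou \cite{SZ} applied it to the negative half of a quantum group, in order to recover Lusztig's folding of canonical bases. Monoidal categorification was introduced in \cite{HL1}, and we use the theorem for simply-laced types in characteristic zero, due to Qin \cite{Q} and to Kashiwara, Kim, Oh, and Park \cite{KKOP}. McNamara \cite{M} used folding to show that cluster monomials of quantum unipotent groups are dual canonical in symmetrizable types. There the folded ring is obtained by taking traces of the automorphism, whereas we obtain an ordinary Grothendieck ring. The compatibility of folding with arbitrary mutations (Lemma~\ref{lem:unfold}) is essentially due to Demonet \cite{De}.

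The paper is arranged as follows. In \S\ref{sec:mod}, we recall the known results that we need, and set up $q$-characters in characteristic $p$. In \S\ref{sec:con}, we construct the functor $\Phi$ and state the three theorems. In \S\ref{sec:fix}, we study how fixed points behave with respect to tensor products, $q$-characters, and mutations. In \S\ref{sec:prf}, we prove the theorems. In \S\ref{sec:app}, we deduce a twining character formula in characteristic zero, and treat the cluster algebras of finite type.

\section{Modules over quantum affine algebras.}
\label{sec:mod}

\subsection{Base fields and Cartan data.}

Fix $p\in\{2,3\}$. Let $\BK$ be an algebraic closure of $\BQ(q)$, and $R$ the localization of $\BZ[q]$ at the prime ideal $(p)$. Let $\CO$ be a valuation ring of $\BK$ dominating $R$. Its residue field $\kk$ is an algebraic closure of $\BF_p(q)$. The letter $\BF$ stands for $\BK$ or $\kk$.

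Throughout this section, $\Fa$ is an affine Lie algebra that is either untwisted and simply-laced, or of a twisted type $X_N^{(p)}$ other than $A_{2n}^{(2)}$. We use the standard notation $I$, $\alpha_i$, $h_i$, $a_{ij}=\alpha_j(h_i)$, $\delta$, $s_i$, $W$. We set $I_0=I\setminus\{0\}$, and denote by $\varpi_i$, $i\in I_0$, the level-zero fundamental weights. The invariant form is normalized so that $d_i:=(\alpha_i,\alpha_i)/2\in\{1,p\}$ and $d_0=1$. We put $q_i=q^{d_i}$.

\subsection{Modules.}

\begin{dfn}\label{dfn:mod}
An \emph{$\Fa$-module over $\BF$} is a finite-dimensional vector space $V=\bigoplus_\mu V_\mu$, graded by $\bigoplus_{i\in I_0}\BZ\varpi_i$, with operators $E_i$, $F_i$, $i\in I$, of degrees $\pm\alpha_i \bmod \delta$, such that
\[
[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},
\qquad\text{where } K_i|_{V_\mu}=q_i^{\mu(h_i)}.
\]
\end{dfn}

Tensor products are defined by $\Delta E_i=E_i\otimes1+K_i\otimes E_i$ and $\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i$. Since $q$ is not a root of unity, the usual representation theory of $U_{q_i}(\mathfrak{sl}_2)$ applies over both fields. Let $U=U_q'(\Fa)$ be the algebra over $\BF$ obtained from Lusztig's integral form, and $U^{\pm}$ its two halves. The next lemma shows that $\Fa$-modules are just the finite-dimensional $U$-modules of type $1$. Its proof is a version of the Gabber-Kac argument.

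\begin{lem}\label{lem:serre}
On every $\Fa$-module, the $E_i$ satisfy all the relations of $U^+$, and the $F_i$ satisfy all the relations of $U^-$.
\end{lem}

\begin{proof}
Let ${}'\mathbf f$ be the free $\BF$-algebra on the set $I$, with its twisted bialgebra structure and its bilinear form \cite[\S1.2]{Lu}. The radical $\Fr$ of the form is a graded biideal containing the relations of $U^+$. Suppose that some homogeneous $x\in\Fr$ gives a nonzero operator $x(E)$ on the module. Choose its degree $\beta=\alpha_{i_1}+\dots+\alpha_{i_n}$ with $n$ minimal.

Modulo the biideal generated by the components of $\Fr$ of smaller height, $x$ is nonzero and primitive. Hence it is fixed by the square of the antipode, which acts in degree $\beta$ by the scalar $q^{(\beta,\beta)-\sum_l(\alpha_{i_l},\alpha_{i_l})}$. Thus $(\beta,\beta)>0$, and so $e:=\beta(h_i)>0$ for some $i$. By minimality and \cite[3.1.6]{Lu}, $x(E)$ commutes with $F_i$. If $v$ is an $i$-highest vector of $h_i$-weight $l$, then $x(E)v$ has $h_i$-weight $l+e$ and is killed by $F_i^{l+1}$, so it is zero. Therefore $x(E)=0$, a contradiction. The proof for the $F_i$ is the same.
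\end{proof}

\subsection{Root vectors.}
\label{subsec:root}

Let $T_i$ denote Lusztig's automorphisms of $U$, and also the operators
\begin{equation}\label{eq:T}
T_iv=\sum_{b-a-c=\mu(h_i)}(-1)^bq_i^{\,b-ac}E_i^{(a)}F_i^{(b)}E_i^{(c)}v
\qquad(v\in V_\mu)
\end{equation}
on modules. They satisfy $T_i(xv)=T_i(x)T_i(v)$; see \cite[Chapters 37 and 41]{Lu}. For $i\in I_0$, let $t_i$ be the translation in the extended affine Weyl group such that $t_i\alpha_j=\alpha_j-\delta_{ij}d_i\delta$ for $j\in I_0$. Put
\[
E_i':=T_{t_i}T_i^{-1}(E_i)\in U^+ ,
\]
a root vector of weight $d_i\delta-\alpha_i$. We use the following results of \cite{B}, \cite{Da}, and \cite[\S3]{BN}. They hold over $\BZ[q^{\pm1}]$, and hence over $\BF$.

\begin{itemize}
\item[(R1)] The $T_{t_i}$ commute with each other, and $T_{t_i}$ fixes $E_j$, $F_j$, $K_j$ for $j\in I_0\setminus\{i\}$.
\item[(R2)] The integral imaginary root vectors $P_{i,n}\in U^+$, $i\in I_0$, $n\ge0$, of weights $nd_i\delta$, commute with each other. We have $P_{i,n}=\mathsf P_n(q_i;E_i,E_i')$, where $\mathsf P_n(q;E,E')$ is a noncommutative polynomial over $\BZ[q^{\pm1}]$ in the divided powers of $E$, $E'$, independent of $\Fa$ and $i$.
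\item[(R3)] $U^+$ is spanned by the products $x_>x_0x_<$. Here $x_0$ is a monomial in the $P_{i,n}$, and $x_>$ (resp., $x_<$) is a monomial in real root vectors of weights $n\delta+\alpha$ (resp., $n\delta-\alpha$), with $\alpha$ a positive root for $I_0$. Moreover, $P_{i,n}-E_i'^{(n)}E_i^{(n)}$ is a combination of such products with $x_<\ne1$.
\end{itemize}

We write $P_i(z)=\sum_{n\ge0}P_{i,n}z^n$, where $P_{i,0}=1$.

\subsection{$q$-characters in characteristic zero.}
\label{subsec:zero}

We consider Laurent monomials in symbols $Y_{i,a}$, $i\in I_0$, $a\in\BF^\times$, where $Y_{i,a}=Y_{i,b}$ if $a^{d_i}=b^{d_i}$. Over $\kk$ this identifies no two distinct symbols. The monomial $m=\prod Y_{i,a}^{u_{i,a}}$ has weight $\mu=\sum u_{i,a}\varpi_i$, and it is \emph{dominant} if all $u_{i,a}\ge0$. Let $V_m\subset V_\mu$ be the subspace on which each $P_i(z)$ has the generalized eigenvalue
\begin{equation}\label{eq:eigen}
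\prod_a(1-c_ia^{d_i}z)^{-u_{i,a}},
\end{equation}
and put $\chi_q(V)=\sum_m(\dim V_m)\,m$. The constants $c_i\in\CO^\times$ are those for which $\chi_q$ is, over $\BK$, the $q$-character of \cite{FR2} or the twisted $q$-character of \cite{H2}. In the simply-laced case, $c_i$ is a fixed power of $q$ times a sign that alternates along the Dynkin diagram. We set
\[
A_{i,a}=Y_{i,aq}Y_{i,aq^{-1}}\prod_{j\in I_0\setminus\{i\}}Y_{j,a}^{a_{ji}} ;
\]
for twisted $\Fa$ this notation is used only over $\kk$. For a set $J\subset I_0$ of pairwise nonadjacent vertices, let $\CK_J$ be the ring generated by the $Y_{l,a}^{\pm1}$, $l\notin J$, and the $Y_{j,a}(1+A_{j,aq}^{-1})$, $j\in J$. We put $\CK=\bigcap_{i\in I_0}\CK_{\{i\}}$.

The following facts are known over $\BK$.

\begin{itemize}
\item[(Q1)] (\cite{FR2}, \cite{FM}, \cite{H2}) We have $V=\bigoplus V_m$, and $\chi_q$ is multiplicative. The simple modules $L(m)$ are parametrized by their highest monomials $m$, which are the dominant monomials. Each is a subquotient of the corresponding tensor product of fundamental modules $L(Y_{i,a})$. The highest and lowest weight spaces of $L(Y_{i,a})$ are one-dimensional. Its lowest monomial is $Y_{i^*,ca}^{-1}$, for a permutation $i\mapsto i^*$ of $I_0$ and some $c\in\CO^\times$ independent of $a$.

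\item[(Q2)] (\cite[\S5]{K}) For $a\in\CO^\times$, the module $L(Y_{i,a})$ has a graded $\CO$-lattice stable under the $E_j$ and $F_j$, namely the span of its global basis.

\item[(Q3)] (\cite{FM}, \cite{N}, \cite{H1}) Let $\Fa$ be simply-laced. Then every $q$-character lies in every $\CK_J$. Let
\[
W^{(i)}_{s,a}=L(m^{(i)}_{s,a}),\qquad m^{(i)}_{s,a}=Y_{i,a}Y_{i,aq^{-2}}\cdots Y_{i,aq^{2-2s}},
\]
be the KR modules. Every monomial of $\chi_q(W^{(i)}_{s,a})$ other than the highest one is $m^{(i)}_{s,a}A_{i,aq}^{-1}$ times a product of elements $A_{j,b}^{-1}$ with $b\in aq^{\BZ}$. Also, the $T$-system holds:
\begin{equation}\label{eq:Tsys}
[W^{(i)}_{s,a}][W^{(i)}_{s,aq^{-2}}]
=[W^{(i)}_{s+1,a}][W^{(i)}_{s-1,aq^{-2}}]
+\prod_{j\in I_0\setminus\{i\}}[W^{(j)}_{s,aq^{-1}}]^{-a_{ji}} .
\end{equation}

\item[(Q4)] (\cite[Theorem~4.15]{H2}) Let $\Fa$ be of type $X_N^{(p)}$. Regard $I_0$ as a set of representatives for the orbits of the automorphism $\sigma$ of order $p$ of the diagram $X_N$, and let $\zeta$ be a primitive $p$-th root of unity. Then $\chi_q(W^{(i)}_{s,a})$ is obtained from the $q$-character of the KR module of type $X_N^{(1)}$ with the same labels by the substitution $Y_{\sigma^l(j),b}\mapsto Y_{j,\zeta^lb}$.
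\end{itemize}

\subsection{$q$-characters in characteristic $p$.}

By (Q2), every subquotient of a tensor product of fundamental modules with parameters in $\CO^\times$ has a stable $\CO$-lattice. Hence it has a \emph{reduction}, which is a module over $\kk$. The $q$-character of a reduction is obtained by reducing the parameters of the symbols $Y_{i,a}$. For a dominant monomial $m$ over $\kk$, lift its parameters to $\CO^\times$, and let $M(m)$ be the tensor product, in any order, of the reductions of the corresponding fundamental modules. Let $L(m)$ be the composition factor of $M(m)$ containing the highest weight. We denote by $\CC$ the category of $\Fa$-modules over $\kk$, and by $K_0(\CC)$ its Grothendieck ring.

\begin{prop}\label{prop:simple}
The $L(m)$ form a complete set of pairwise nonisomorphic simple objects of $\CC$. The map $\chi_q$ is an injective ring homomorphism on $K_0(\CC)$, and the classes $[M(m)]$ form a basis of $K_0(\CC)$.
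\end{prop}

\begin{proof}
{\bf Step 1.} We show that a graded $U^+$-stable subspace $N$ of a module is a submodule (cf.\ \cite{BT}). If $\mu(h_i)=-n\le0$, then $E_i^n:N_\mu\to N_{s_i\mu}$ is injective. Hence $\sum_\mu\mu(h_i)\dim N_\mu\ge0$ for each $i\in I$. A linear combination of the $h_i$ with positive coefficients vanishes on all weights, so all these maps are bijective. Therefore $N$ is spanned by vectors $E_i^lv$, where $v\in N$ has $h_i$-weight $-n\le 0$ and $E_i^{n+1}v=0$. Such a vector $v$ is killed by $F_i$, and so $N$ is stable under $F_i$. Applying this to graphs, we also see that a graded $U^+$-linear map is a homomorphism of modules.

{\bf Step 2.} Let $L$ be simple. Let $\mu$ be a weight of $L$ that is minimal for the order defined by the $\alpha_i$, $i\in I_0$, and let $v\in L_\mu$ be a common eigenvector of the $P_{i,n}$. By (R3), the $\mu$-component of $xv$, for $x\in U^+$, is a multiple of $v$ determined by the eigenvalues. By Step~1, $L=U^+v$, and a homogeneous $x$ kills $v$ if and only if $yxv$ has zero $\mu$-component for all $y\in U^+$. Thus $L$ is determined by $\mu$ and the eigenvalues.

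Again by (R3), $P_{i,n}v=E_i'^{(n)}E_i^{(n)}v$. This vanishes for $n>-\mu(h_i)$. It is nonzero for $n=-\mu(h_i)$, because $E_i'$ is conjugate to a Chevalley generator and has weight $-\alpha_i \bmod\delta$. So the eigenvalue of $P_i(z)$ is a polynomial of degree $-\mu(h_i)$ with constant term $1$. By (Q1), every such family of polynomials occurs on the lowest weight vector of some $M(m)$. Hence $L$ is the composition factor of $M(m)$ containing the lowest weight. By Weyl group symmetry, this factor is $L(m)$. The same argument shows that $L(m)$ does not depend on the choices made for $M(m)$.

{\bf Step 3.} The highest monomial of $L(m)$ is $m$. So the $L(m)$ are pairwise nonisomorphic, and $\chi_q$ is injective. The $[M(m)]$ are unitriangular with respect to the $[L(m)]$, and hence form a basis. On these classes $\chi_q$ is multiplicative by (Q1).
\end{proof}

In particular, a module over $\kk$ is simple if its $q$-character has only one dominant monomial, counted with multiplicity.

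\begin{lem}\label{lem:KR}
{\rm(1)} For $a\in\CO^\times$, a reduction of the KR module $W^{(i)}_{s,a}$ is simple. We denote it by the same symbol, with $a\in\kk^\times$. These modules satisfy the assertion of {\rm(Q3)} on monomials, and \eqref{eq:Tsys}, also for twisted $\Fa$. Their $q$-characters lie in $\CK$.

\noindent{\rm(2)} Fix $a\in\kk^\times$. Any tensor product of modules $W^{(i)}_{s,b}$ with $b\in\{a,aq^{-1}\}$ has only one dominant monomial, and hence is simple.
\end{lem}

\begin{proof}
Suppose that $\Fa$ is twisted. Since $\zeta$ reduces to $1$ in $\kk$, the substitution in (Q4) reduces to $Y_{\sigma^l(j),b}\mapsto Y_{j,b}$. It sends the monomial $A_{\sigma^l(i),b}$ of type $X_N$ to $A_{i,b}$, because $a_{ji}$ is the sum of the entries $(j',i)$ of the Cartan matrix of $X_N$ over the $j'$ in the orbit of $j$. Thus it sends $\CK_J$ into $\CK_{\{i\}}$, where $J$ is the orbit of $i$. So, for any $\Fa$, all the assertions of (1) except simplicity follow from (Q3).

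Now consider a monomial of the tensor product in (2) other than the highest one. It is the highest monomial times a product of elements $A_{j,aq^n}^{-1}$, and the largest $n$ that occurs is nonnegative. For this $n$, the factor $Y_{j,aq^{n+1}}^{-1}$ cannot be cancelled. This proves (2), and also the simplicity in (1).
\end{proof}

\subsection{Cluster algebras.}
\label{subsec:cluster}

Fix $\xi:I_0\to\{0,-1\}$ taking different values at adjacent vertices. Let $\CC^-\subset\CC$ consist of the modules whose composition factors are of the form $L(m)$, with $m$ a monomial in the $Y_{i,q^{\xi_i-2l}}$, $l\ge0$. If $m$ and $m\prod A_{j,q^n}^{-1}$ are both dominant, then $m$ contains $Y_{j,q^{n+1}}$ for the largest $n$ that occurs, and $Y_{j,q^{n-1}}$ for the smallest one. Also, the parity condition on the parameters holds for all monomials of the fundamental modules in $\CC^-$, by the simply-laced case \cite{HL1} and (Q4). It follows that $\CC^-$ is closed under tensor products, and that $K_0(\CC^-)$ is the polynomial ring in the $[L(Y_{i,q^{\xi_i-2l}})]$.

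Following \cite{HL2} and \cite{JLO}, consider the quiver with vertex set $I_0\times\BZ_{\ge1}$ and arrows
\begin{equation}\label{eq:quiver}
(i,s+1)\to(i,s),\qquad
(i,s)\to(j,s)\to(i,s+1)\quad\text{if $a_{ij}<0$ and $\xi_i>\xi_j$}.
\end{equation}
Define a skew-symmetrizable matrix $B=(b_{uv})$ as follows. For an arrow from $u=(i,s)$ to $v=(j,s')$, put $(b_{uv},b_{vu})=(1,-1)$ if $i=j$, and $(b_{uv},b_{vu})=(-a_{ij},a_{ji})$ if $i\ne j$. All other entries are zero. The elements
\[
x_{i,s}:=[W^{(i)}_{s,q^{\xi_i}}]\in K_0(\CC^-)
\]
are algebraically independent, as their highest monomials show. Let $\CA$ be the cluster algebra \cite{FZ1} with this initial seed, inside the fraction field of $K_0(\CC^-)$. Only finite sequences of mutations are allowed. The exchange relations are
\[
x_vx_v'=M_v^++M_v^-,\qquad M_v^{\pm}=\prod_ux_u^{\max(\pm b_{uv},0)} .
\]
A \emph{cluster monomial} is a monomial in the variables of a single seed. By \cite{FZ1}, each element of $\CA$ is a Laurent polynomial in every seed.

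\begin{lem}\label{lem:inc}
We have $K_0(\CC^-)\subset\CA$. In every seed, the columns of the exchange matrix are linearly independent.
\end{lem}

\begin{proof}
We use the mutation sequence of \cite{HL2}. For the moment, allow any function $\xi$ with $|\xi_i-\xi_j|=1$ for adjacent $i$, $j$, and let $i$ be a local maximum. Mutate at $(i,1),(i,2),\dots$ in turn. By induction on $s$, when the turn of $(i,s)$ comes, the arrows at this vertex are $(i,s\pm1)\to(i,s)$ and $(i,s)\to(j,s)$, for $j$ adjacent to $i$. The mutation reverses them, cancels $(j,s)\to(i,s+1)$, and creates $(i,s-1)\to(j,s)$. Thus the exchange relation is \eqref{eq:Tsys}, and the new variable is $[W^{(i)}_{s,q^{\xi_i-2}}]$. After enough steps, the seed agrees, for all $s$ up to any prescribed bound, with the seed attached to the function obtained by lowering $\xi_i$ by $2$. Repeating this, we obtain every generator of $K_0(\CC^-)$ as a cluster variable.

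Among the rows $(j,s')$ in which the column $(i,s)$ of $B$ has a nonzero entry, $(i,s+1)$ is the only one that minimizes $\xi_j-2s'$. Hence the columns of $B$ are independent. A mutation multiplies the matrix on both sides by invertible matrices, so it preserves this property.
\end{proof}

The following theorem is our main input from characteristic zero.

\begin{thm}[{\cite{Q}, \cite{KKOP}}]\label{thm:known}
Let $\Fa$ be simply-laced. For every cluster monomial $x$ of $\CA$, there is a simple module over $\BK$, with parameters as in the definition of $\CC^-$, whose reduction has class $x$.
\end{thm}

Here we have identified $K_0(\CC^-)$ with its counterpart over $\BK$; the two rings have the same image under $\chi_q$.

\section{Construction of modules over twisted quantum affine algebras.}
\label{sec:con}

\subsection{Diagram automorphisms and orbit Lie algebras.}

From now on, $(\Fg,\omega)$ is one of the following pairs, where $\omega$ fixes the vertex $0$ and has order $p$. The cases are named as in \cite[\S2.1]{NS}.
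\[
\begin{array}{c|c|c|c|c}
\text{Case} & \Fg & p & \ha{\Fg} & \ha{I}_0\\ \hline
\text{(a)} & A_{2n-1}^{(1)}\ (n\ge2) & 2 & D_{n+1}^{(2)} & B_n\\
\text{(c)} & D_{n+1}^{(1)}\ (n\ge3) & 2 & A_{2n-1}^{(2)} & C_n\\
\text{(d)} & D_4^{(1)} & 3 & D_4^{(3)} & G_2\\
\text{(e)} & E_6^{(1)} & 2 & E_6^{(2)} & F_4
\end{array}
\]
We use the notation of \S\ref{sec:mod} for $\Fa=\Fg$, and the same notation with hats for $\Fa=\ha{\Fg}$. The index set $\ha{I}$ is the set of $\omega$-orbits in $I$, and each orbit consists of pairwise nonadjacent vertices. For $\eta,\kappa\in\ha{I}$ and $j\in\eta$, we have
\[
\ha{a}_{\eta\kappa}=\sum_{l\in\kappa}a_{jl},\qquad d_\eta=|\eta| .
\]
We identify the weights for $\ha{\Fg}$ with the $\omega$-invariant weights for $\Fg$, so that $\ha{\varpi}_\eta=\sum_{j\in\eta}\varpi_j$, $\ha{\alpha}_\eta=\sum_{j\in\eta}\alpha_j$, and $\ha{\delta}=\delta$. The Weyl group $\ha{W}$ is the group of $\omega$-invariant elements of $W$. Its generators are $s_\eta=\prod_{j\in\eta}s_j$, and a reduced word in $\ha{W}$ gives a reduced word in $W$. The function $\xi$ is constant on orbits, and we use it for $\ha{\Fg}$ as well.

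For a monomial $m$ for $\ha{\Fg}$ over $\kk$, let $\ti{m}$ be its image under $Y_{\eta,a}\mapsto\prod_{j\in\eta}Y_{j,a}$. This is a bijection onto the set of $\omega$-invariant monomials for $\Fg$, and it sends $A_{\eta,a}$ to $\prod_{j\in\eta}A_{j,a}$.

\subsection{Fixed points modulo traces.}
\label{subsec:Phi}

An \emph{equivariant module} is a $\Fg$-module $X$ over $\kk$ with a linear operator $\omega$ such that
\[
\omega^p=1,\qquad \omega X_\mu=X_{\omega\mu},\qquad
\omega E_j=E_{\omega(j)}\omega,\qquad \omega F_j=F_{\omega(j)}\omega .
\]
The twist of $L(m)$ by $\omega$ is $L(\omega m)$. If $m$ is invariant, then the intertwiner fixing the highest weight vector makes $L(m)$ equivariant. This is the only equivariant structure on $L(m)$, since $\kk$ has no nontrivial $p$-th root of unity. We call such a simple module \emph{invariant}.

Put $\Tr=1+\omega+\cdots+\omega^{p-1}=(1-\omega)^{p-1}$, and
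\[
\Phi(X):=X^\omega/\Tr X .
\]
This is the Tate cohomology group $\ha{H}^0(\langle\omega\rangle,X)$. It vanishes on free $\kk\langle\omega\rangle$-modules, so $\Phi(X)=\bigoplus\Phi(X_\mu)$, the sum being over the invariant weights $\mu$. The algebra $U^\omega$ acts on $\Phi(X)$, and its ideal $\Tr U$ acts by zero.

Let $D\subset U$ be a subalgebra whose $p$ conjugates commute with each other, and put
\[
\Nm(x)=x\,\omega(x)\cdots\omega^{p-1}(x)\qquad\text{for } x\in D .
\]
The mixed terms in $\Nm(x+y)$ are permuted freely by $\omega$. Hence
\begin{equation}\label{eq:Nm}
\Nm:D\to U^\omega/\Tr U\ \text{ is a ring homomorphism, and }\Nm(c)=c^p\text{ for }c\in\kk .
\end{equation}
Note that $f(q)^p=f(q^p)$ for $f\in\BF_p(q)$.

\begin{prop}
The operators $E_\eta=\prod_{j\in\eta}E_j$ and $F_\eta=\prod_{j\in\eta}F_j$, $\eta\in\ha{I}$, make $\Phi(X)$ a $\ha{\Fg}$-module over $\kk$.
\end{prop}

\begin{proof}
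These operators have the right degrees, and $[E_\eta,F_\kappa]=0$ for $\eta\ne\kappa$. The formula for $[E_\eta,F_\eta]$ is clear if $|\eta|=1$. If $|\eta|=p$, take $j\in\eta$ and apply \eqref{eq:Nm} to the formula for $[E_j,F_j]$, with $D$ generated by $E_j$, $F_j$, $K_j^{\pm1}$. By Lemma~\ref{lem:serre}, there is nothing more to check.
\end{proof}

\subsection{Main results.}

We normalize the spectral parameters for $\ha{\Fg}$ as in Proposition~\ref{prop:qchar} below.

\begin{thm}\label{thm:ring}
The map $\chi_q$ is a ring isomorphism from $K_0(\ha{\CC})$ onto the ring $\ha{\CK}$ of folded characters. In particular, the $\chi_q(\ha{L}(m))$ form a basis of $\ha{\CK}$ with nonnegative coefficients and nonnegative structure constants.
\end{thm}

\begin{thm}\label{thm:KR}
For every dominant monomial $m$, the simple module $\ha{L}(m)$ occurs exactly once as a composition factor of $\Phi(L(\ti{m}))$. For $\eta\in\ha{I}_0$, $s\ge1$, and $a\in\kk^\times$, the module $\bigotimes_{j\in\eta}W^{(j)}_{s,a}$ is simple and invariant,\[
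\Phi\Bigl(\bigotimes_{j\in\eta}W^{(j)}_{s,a}\Bigr)\cong\ha{W}^{(\eta)}_{s,a},
\]
and the right-hand side is the reduction of the twisted KR module of characteristic zero.
\end{thm}

\begin{thm}\label{thm:main}
We have $K_0(\ha{\CC}^-)=\ha{\CA}$. Every cluster monomial of $\ha{\CA}$ is the class of a simple module $\ha{L}(m)$, and for this $m$ we have $\ha{L}(m)\cong\Phi(L(\ti{m}))$.
\end{thm}

The plan for Theorem~\ref{thm:main} is as follows. In \S\ref{subsec:crit}, we show that simplicity of cluster monomials passes from a seed to an adjacent one, as soon as the new cluster variable is the class of some module. In \S\ref{subsec:prf}, we obtain such a module by applying $\Phi$ to the product of the exchange relations along an orbit.

\section{Fixed points under the action of $\omega$.}
\label{sec:fix}

\subsection{Composition factors and tensor products.}

For elements $x$, $y$ of a Grothendieck group, we write $x\le y$ if $y-x$ is the class of a module.

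\begin{lem}\label{lem:half}
For an equivariant module $X$, we have
\[
[\Phi(X)]\le\sum_{L}[X:L]\,[\Phi(L)],
\]
where $L$ runs over the invariant simple modules.
\end{lem}

\begin{proof}
By the long exact sequence of Tate cohomology, $\Phi$ sends a short exact sequence to a sequence that is exact in the middle. So we may assume that $X$ is simple as an equivariant module. Let $L\subset X$ be a simple submodule. If $L$ is not invariant, then $X=\bigoplus_l\omega^lL$ is free over $\kk\langle\omega\rangle$, and $\Phi(X)=0$. If $L$ is invariant, then $\omega$ acts unipotently on $\Hom_U(L,X)$. A nonzero fixed vector gives an equivariant isomorphism $L\cong X$.
\end{proof}

\begin{lem}\label{lem:tensor}
Let $X$ be an invariant simple module such that $\Phi(X)$ is simple. Then $\Phi(X\otimes Y)\cong\Phi(X)\otimes\Phi(Y)$ for every equivariant module $Y$.
\end{lem}

\begin{proof}
The inclusion $X^\omega\otimes Y^\omega\subset(X\otimes Y)^\omega$ induces a map $\Phi(X)\otimes\Phi(Y)\to\Phi(X\otimes Y)$. It is a homomorphism of $\ha{\Fg}$-modules, because
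\[
\Delta(E_\eta)\equiv E_\eta\otimes1+\Bigl(\prod_{j\in\eta}K_j\Bigr)\otimes E_\eta
\pmod{\Tr(U\otimes U)},
\]
and similarly for $F_\eta$.

The image of $X^\omega\cap(1-\omega)X$ in $\Phi(X)$ is a submodule that does not contain the highest weight vector. Hence it is zero. This means that all the Jordan blocks of $\omega$ on $X$ have size $1$ or $p$. The map above is bijective for a trivial $\kk\langle\omega\rangle$-module in place of $X$, and both sides vanish for a free one. This proves the lemma.
\end{proof}

\subsection{$q$-characters of fixed points.}

\begin{prop}\label{prop:qchar}
After multiplying all the spectral parameters for $\ha{\Fg}$ by a common unit, we have
\[
\Phi(X)_m=\Phi(X_{\ti{m}})
\]
for every equivariant module $X$ and every monomial $m$ for $\ha{\Fg}$.
\end{prop}

\begin{proof}
{\bf Step 1.} For $\eta\in\ha{I}$, the operator $\prod_{j\in\eta}T_j$ on $X$ commutes with $\omega$. It induces the operator $\ha{T}_\eta$ on $\Phi(X)$. Indeed, for $|\eta|=p$ this follows by applying \eqref{eq:Nm} to \eqref{eq:T}, on the space of an invariant weight. Hence $T_w$ induces $\ha{T}_w$ for all $w\in\ha{W}$.

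Now let $\eta\in\ha{I}_0$ and $t=\prod_{j\in\eta}t_j$. Then $t$ is $\omega$-invariant, and it acts on the roots of $\ha{\Fg}$ as $\ha{t}_\eta$. Write $ts_\eta=w\tau$, with $w\in W$ and $\tau$ a diagram automorphism. Both factors are $\omega$-invariant, and $\ha{E}_\eta'=\ha{T}_w(\ha{E}_{\tau(\eta)})$ by definition. On the other hand, (R1) gives, for $j\in\eta$,
\[
T_w(E_{\tau(j)})=T_t\Bigl(\prod_{l\in\eta}T_l^{-1}\Bigr)(E_j)=T_{t_j}T_j^{-1}(E_j)=E_j' .
\]
Therefore $\ha{E}_\eta'$ acts on $\Phi(X)$ as $\prod_{j\in\eta}E_j'$.

{\bf Step 2.} By (R1), the subalgebras generated by $E_j$, $E_j'$ for different $j\in\eta$ commute with each other. So (R2) and \eqref{eq:Nm} show that $\ha{P}_{\eta,n}$ acts on $\Phi(X)$ as $\prod_{j\in\eta}P_{j,n}$.

Since $\omega$ permutes the spaces $X_{m'}$, we have $\Phi(X)=\bigoplus_m\Phi(X_{\ti{m}})$. Let $m=\prod Y_{\eta,a}^{u_{\eta,a}}$ and $j\in\eta$. The generalized eigenvalue of $\ha{P}_\eta(z)$ on $\Phi(X_{\ti{m}})$ is obtained from \eqref{eq:eigen} by raising every coefficient to the power $d_\eta$. Thus it is
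\[
\prod_a\bigl(1-c_j^{d_\eta}a^{d_\eta}z\bigr)^{-u_{\eta,a}} .
\]
So the assertion holds up to a substitution $Y_{\eta,a}\mapsto Y_{\eta,b_\eta a}$, with constants $b_\eta\in\kk^\times$ independent of $X$.

{\bf Step 3.} It remains to see that all the $b_\eta$ are equal. Take $X=L(\ti{Y}_{\eta,1})$. Its weight space of weight $s_\eta\ha{\varpi}_\eta$ is one-dimensional, with monomial $\prod_{j\in\eta}Y_{j,1}A_{j,q}^{-1}$. The module $\Phi(X)$ has the composition factor $\ha{L}(Y_{\eta,b_\eta})$, whose monomial of this weight is $Y_{\eta,b_\eta}A_{\eta,b_\eta q}^{-1}$ by Lemma~\ref{lem:KR}. Comparing the two, we get $b_\kappa=b_\eta$ for every $\kappa\in\ha{I}_0$ adjacent to $\eta$.
\end{proof}

\subsection{Mutations along orbits.}

The automorphism $\omega$ acts on the vertices $(j,s)$ and preserves $B$. We identify its orbits with the vertices $(\eta,s)$ for $\ha{\Fg}$. Then, for orbits $\mathbf u$, $\mathbf v$ and $u\in\mathbf u$, we have
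\begin{equation}\label{eq:fold}
\ha{b}_{\mathbf{uv}}=\sum_{v\in\mathbf v}b_{uv}.
\end{equation}
An \emph{orbit mutation} consists of the mutations at all the vertices of one orbit. For the next lemma we follow the method of \cite{De}.

\begin{lem}\label{lem:unfold}
After any sequence of orbit mutations, the following hold.
\begin{itemize}
\item[\rm(1)] The exchange matrix is $\omega$-invariant, and $\omega(x_v)=x_{\omega(v)}$ for all $v$.
\item[\rm(2)] If $v$, $v'$ lie in the same orbit, then $b_{vv'}=0$, and $b_{uv}b_{uv'}\ge0$ for all $u$.
\item[\rm(3)] Equation \eqref{eq:fold} holds, where its left-hand side refers to the matrix obtained from $\ha{B}$ by the corresponding sequence of mutations.
\end{itemize}
\end{lem}

\begin{proof}
If (1)--(3) hold in a seed, then the mutations at the vertices of an orbit commute, and the mutation rule gives (1) and (3) for the next seed. So it suffices to prove (2), assuming the lemma for all the preceding seeds of the sequence.

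Let $c\in W$ be the Coxeter element in which the $s_j$ with $\xi_j=0$ come first, then those with $\xi_j=-1$, and finally $s_0$. It is $\omega$-invariant, and the word $c^N$ is reduced for all $N$ by \cite{Sp}. We use the following results on the category of modules attached to $c^N$ over the complex preprojective algebra of $\Fg$; see \cite[Chapter~II]{BIRS}, \cite[\S2]{GLS}, and \cite[\S5]{KR}.

This category has a cluster-tilting object with summands indexed by $I\times\{1,\dots,N\}$, of which those with second index $N$ are frozen. Its quiver on the vertices $(j,s)$, $j\in I_0$, $s<N$, is \eqref{eq:quiver}, up to reversal of all arrows. Mutation of cluster-tilting objects induces mutation of quivers, and there are no loops or $2$-cycles. The endomorphism algebra $\mathcal E$ of a cluster-tilting object has finite global dimension. Its simple modules at nonfrozen vertices satisfy $\Ext^2_{\mathcal E}(S_u,S_v)\cong\Ext^1_{\mathcal E}(S_v,S_u)^*$.

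Take $N$ so large that all the vertices under consideration are nonfrozen. Let $Z$ be the cluster-tilting object obtained by the given sequence of mutations. Then $\omega$ permutes the summands of $Z$ as it permutes the vertices. Replacing $Z$ by the sum of its twists, we may assume that $\omega$ acts on its endomorphism algebra $\mathcal E$. The skew group algebra $\mathcal E\rtimes\langle\omega\rangle$ has finite global dimension. Write its basic algebra as $\BC Q/J$, and let $\mathfrak m$ be the arrow ideal of $\BC Q$. By \cite{Le}, every nilpotent element of $\BC Q/J$ is a sum of commutators.

By invariance, a failure of (2) can involve only orbits with $p$ elements. Such an orbit $\mathbf v$ gives a vertex of $Q$, whose simple module $S_{\mathbf v}$ is induced from $S_v$, $v\in\mathbf v$. For two such orbits and $u\in\mathbf u$, we have
\[
\Ext^i(S_{\mathbf u},S_{\mathbf v})=\bigoplus_{v\in\mathbf v}\Ext^i_{\mathcal E}(S_u,S_v).
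\]
If $Q$ had a loop, its coefficient would be a linear form vanishing on $J$ and on commutators, but not on the loop. This is impossible. Hence $\Ext^1(S_{\mathbf v},S_{\mathbf v})=0$, which gives $b_{vv'}=0$. By duality, $\Ext^2(S_{\mathbf v},S_{\mathbf v})=0$ as well. Therefore, for the idempotent $e$ at $\mathbf v$,
\[
eJe=e(\mathfrak mJ+J\mathfrak m)e\subset\mathfrak m^3 .
\]
If $b_{uv}b_{uv'}<0$, then $Q$ has a $2$-cycle $\alpha$, $\beta$ between $\mathbf u$ and $\mathbf v$. The sum of the coefficients of $\alpha\beta$ and $\beta\alpha$ then vanishes on $J$ and on commutators, but not on the nilpotent element $\alpha\beta$. This contradiction proves (2).
\end{proof}

\section{Proof of the main results.}
\label{sec:prf}

\subsection{Proof of Theorem~\ref{thm:ring}.}

By Proposition~\ref{prop:simple}, $\chi_q$ is an injective ring homomorphism whose image is generated by the $q$-characters of the fundamental modules. These lie in $\ha{\CK}$ by Lemma~\ref{lem:KR}\,(1).

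Conversely, let $f\in\ha{\CK}$ be nonzero. An element of $\ha{\CK}_{\{\eta\}}$ is a linear combination of products $m\prod_a(1+A_{\eta,aq}^{-1})^{u_{\eta,a}}$, in which the exponents $u_{\eta,a}$ of $Y_{\eta,a}$ in $m$ are nonnegative. Hence every monomial $m$ of maximal weight in $f$ is dominant. Subtracting multiples of the $\chi_q(\ha{L}(m))$, we can remove these monomials. Only finitely many dominant weights lie below a given weight, so after finitely many repetitions we reach $0$. Thus $\chi_q$ is onto $\ha{\CK}$. \qed

\subsection{Proof of Theorem~\ref{thm:KR}.}

By Proposition~\ref{prop:qchar}, the highest weight space of $\Phi(L(\ti{m}))$ is one-dimensional, with monomial $m$. This gives the first assertion.

By Lemma~\ref{lem:KR}\,(2), the module $X=\bigotimes_{j\in\eta}W^{(j)}_{s,a}$ has only one dominant monomial, namely $\ti{m}$ with $m=m^{(\eta)}_{s,a}$. So $X$ is simple and invariant. By Proposition~\ref{prop:qchar}, $m$ is the only dominant monomial of $\Phi(X)$. Hence $\Phi(X)\cong\ha{L}(m)$. This is the reduction of the twisted KR module, by Lemma~\ref{lem:KR}\,(1). \qed

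\subsection{A criterion for simplicity.}
\label{subsec:crit}

In this subsection, $\Fa$ is $\Fg$ or $\ha{\Fg}$. We call a seed \emph{monoidal} if all its cluster monomials are classes of simple modules in $\CC^-$. The initial seed is monoidal by Lemma~\ref{lem:KR}\,(2).

\begin{lem}\label{lem:crit}
Let $v$ be a vertex of a monoidal seed. Suppose that there is a nonzero module $X'$ in $\CC^-$ such that
\[
x_v[X']\le M_v^++M_v^- .
\]
Then $[X']=x_v'$, and the seed obtained by mutation at $v$ is monoidal.
\end{lem}

\begin{proof}
We write $M^\pm=M_v^\pm$. By Lemma~\ref{lem:inc}, $y:=M^+/M^-$ is a nonconstant Laurent monomial in the $x_u$, $u\ne v$. We first prove the following claim.

\emph{Let $n\ge0$, let $x$ be a monomial in the $x_u$, $u\ne v$, and let $L$ be a nonzero module in $\CC^-$ with $x_v^n[L]\le x\,(M^++M^-)^n$. Then equality holds.}

Indeed, the elements $x(M^+)^l(M^-)^{n-l}$, $0\le l\le n$, are classes of distinct simple modules. Hence $x_v^n[L]=x(M^-)^nf(y)$, where $f(y)=\sum_{l=0}^nf_ly^l$ is nonzero and has integer coefficients with $0\le f_l\le\binom nl$. It follows that
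\[
[L]=x\,(x_v')^n\,\frac{f(y)}{(1+y)^n}.
\]
By Lemma~\ref{lem:inc}, $[L]$ is a Laurent polynomial in the mutated seed. So $(1+y)^n$ divides $f(y)$, and then $f(y)=(1+y)^n$ because $f_0\le1$. This proves the claim.

Taking $n=1$, $x=1$, and $L=X'$, we get $[X']=x_v'$. Consequently, each cluster monomial $x(x_v')^n$ of the mutated seed is the class of a module. The claim applies to any composition factor $L$ of this module, and shows that $[L]=x(x_v')^n$.
\end{proof}

\begin{prop}\label{prop:ADE}
For $\Fa=\Fg$, every seed is monoidal.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:known}, every cluster variable is the class of a module over $\kk$. So the assertion follows from Lemma~\ref{lem:crit}, by induction on the number of mutations.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}.}
\label{subsec:prf}

Consider a seed $(\ha{x}_{\mathbf v})$ of $\ha{\CA}$, and the seed $(x_v)$ of $\CA$ obtained by the corresponding sequence of orbit mutations. For a finitely supported family $\mathbf n=(n_{\mathbf v})$ of nonnegative integers, Proposition~\ref{prop:ADE} gives a simple $\Fg$-module $X(\mathbf n)$ over $\kk$ with
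\[
[X(\mathbf n)]=\prod_{\mathbf v}\prod_{v\in\mathbf v}x_v^{n_{\mathbf v}} .
\]
It is invariant by Lemma~\ref{lem:unfold}\,(1). We write $X_{\mathbf v}$ for the module with class $\prod_{v\in\mathbf v}x_v$. Then $X(\mathbf n)\cong\bigotimes X_{\mathbf v}^{\otimes n_{\mathbf v}}$ as equivariant modules, by the uniqueness of the equivariant structure.

We prove the following statement by induction on the number of mutations.
\begin{equation}\label{eq:ind}
\text{The seed $(\ha{x}_{\mathbf v})$ is monoidal, and $[\Phi(X_{\mathbf v})]=\ha{x}_{\mathbf v}$ for all $\mathbf v$.}
\end{equation}
By Lemma~\ref{lem:tensor}, this statement implies that
\begin{equation}\label{eq:ind2}
[\Phi(X(\mathbf n))]=\prod_{\mathbf v}\ha{x}_{\mathbf v}^{\,n_{\mathbf v}}\qquad\text{for all }\mathbf n .
\end{equation}
For the initial seed, \eqref{eq:ind} holds by Lemma~\ref{lem:KR}\,(2) and Theorem~\ref{thm:KR}. Assume it for a given seed, and mutate at $\mathbf v$. Let $X_{\mathbf v}'$ be the invariant simple module with class $\prod_{v\in\mathbf v}x_v'$.

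\paragraph{Step 1.}
Since $b_{vv'}=0$ for $v,v'\in\mathbf v$, we have
\[
[X_{\mathbf v}\otimes X_{\mathbf v}']
=\prod_{v\in\mathbf v}(M_v^++M_v^-)
=\sum_{S\subset\mathbf v}\ \prod_{v\in S}M_v^+\prod_{v\in\mathbf v\setminus S}M_v^- .
\]
Each term on the right is a cluster monomial, and hence is the class of a simple module. By Lemma~\ref{lem:inc}, the monomials $M_v^+/M_v^-$ are multiplicatively independent. So different subsets $S$ give different simple modules, and $\omega$ permutes these modules as it permutes the subsets. Thus the only invariant composition factors of $X_{\mathbf v}\otimes X_{\mathbf v}'$ are those for $S=\mathbf v$ and $S=\emptyset$, each occurring once. We denote them by $X^+$ and $X^-$.

\paragraph{Step 2.}
For $u\in\mathbf u$, Lemma~\ref{lem:unfold}\,(2) and (3) give
\[
\sum_{v\in\mathbf v}\max(\pm b_{uv},0)=\max(\pm\ha{b}_{\mathbf{uv}},0).
\]
Hence $X^\pm=X(\mathbf n^\pm)$ with $n^\pm_{\mathbf u}=\max(\pm\ha{b}_{\mathbf{uv}},0)$. By \eqref{eq:ind2}, we have $[\Phi(X^\pm)]=\ha{M}_{\mathbf v}^\pm$. Now Lemmas~\ref{lem:tensor} and \ref{lem:half} yield
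\[
\ha{x}_{\mathbf v}\,[\Phi(X_{\mathbf v}')]
=[\Phi(X_{\mathbf v}\otimes X_{\mathbf v}')]
\le\ha{M}_{\mathbf v}^++\ha{M}_{\mathbf v}^- .
\]
The module $\Phi(X_{\mathbf v}')$ is nonzero, since it contains the image of the highest weight vector. It lies in $\ha{\CC}^-$. Indeed, by Proposition~\ref{prop:qchar} its dominant monomials come from dominant monomials of $X_{\mathbf v}'$, and these involve only the symbols allowed in $\CC^-$ (see \S\ref{subsec:cluster}). Therefore Lemma~\ref{lem:crit} applies. It shows that $[\Phi(X_{\mathbf v}')]=\ha{x}_{\mathbf v}'$, and that the mutated seed is monoidal. This completes the induction.

\medskip
Thus every cluster monomial of $\ha{\CA}$ is the class of a simple module $\Phi(X(\mathbf n))$ in $\ha{\CC}^-$. If this module is $\ha{L}(m)$, then $X(\mathbf n)=L(\ti{m})$ by Proposition~\ref{prop:qchar}. In particular $\ha{\CA}\subset K_0(\ha{\CC}^-)$, and the opposite inclusion is Lemma~\ref{lem:inc}. \qed

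\section{Twining characters and cluster algebras of finite type.}
\label{sec:app}

\subsection{Twining characters in characteristic zero.}

Let $m$ be a dominant monomial for $\ha{\Fg}$ with parameters in $q^{\BZ}$. Let $V$ be the simple $\Fg$-module over $\BK$ with highest monomial $\ti{m}$. We let $\omega$ act on $V$ by the intertwiner that fixes a highest weight vector $v$.

\begin{prop}\label{prop:twining}
Suppose that $\ha{L}(m)$ is a KR module, or that its class is a cluster monomial of $\ha{\CA}$. Then
\[
\sum_{m'}\tr(\omega\,|\,V_{\ti{m}'})\,m'=\chi_q(\ha{L}(m)).
\]
In particular, the twining character of $\bigotimes_{j\in\eta}W^{(j)}_{s,a}$ over $\BK$ is the character of the twisted KR module $\ha{W}^{(\eta)}_{s,a}$ over $\BK$, for all $\eta$ and $s$.
\end{prop}

\begin{proof}
The module $V$ is defined over $\BQ(q)$. Let $V_R$ be the $\omega$-stable $R$-lattice generated from $v$ by the $E_j$ and $F_j$. By Lemma~\ref{lem:KR}, or by Theorem~\ref{thm:known} and Proposition~\ref{prop:ADE}, the reduction $V_R\otimes_R\kk$ is $L(\ti{m})$. Since $p$ kills Tate cohomology, we have an exact sequence
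\[
0\to\ha{H}^0(V_R)\to\ha{H}^0(V_R/pV_R)\to\ha{H}^1(V_R)\to0 .
\]
After extension of scalars to $\kk$, the middle term is $\Phi(L(\ti{m}))=\ha{L}(m)$, and the left term is a submodule containing the image of $v$. Hence $\ha{H}^1(V_R)=0$.

Distinct monomials with parameters in $q^{\BZ}$ remain distinct modulo $p$. So $V_R$ is the direct sum of its intersections with the spaces $V_{m''}$. Finally, for any $R\langle\omega\rangle$-lattice, the trace of $\omega$ is the length of $\ha{H}^0$ minus the length of $\ha{H}^1$. Indeed, both sides are additive and depend only on the rational representation (Herbrand), and they agree on $R$ and on $R\langle\omega\rangle$. The formula now follows from Proposition~\ref{prop:qchar}. The last assertion follows from it, since reduction preserves characters, and the spectral parameter affects neither side.
\end{proof}

For crystals, the corresponding comparison of characters in \cite[\S5]{NS} had to omit one vertex in Case~(d) and two vertices in Case~(e).

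\subsection{Cluster algebras of finite type.}

Let $\ha{\CA}_1\subset\ha{\CA}$ be the cluster algebra with mutable variables $\ha{x}_{\eta,1}$ and frozen variables $\ha{x}_{\eta,2}$, the latter not inverted. By \cite{FZ2}, it is of finite type $B_n$, $C_n$, $G_2$, or $F_4$. Let $\ha{\CC}_1\subset\ha{\CC}^-$ be the subcategory defined by allowing only the symbols $Y_{\eta,q^{\xi_\eta}}$ and $Y_{\eta,q^{\xi_\eta-2}}$. The next result is the analog for these types of the categorification proposed in \cite{HL1} for types $A$, $D$, $E$.

\begin{prop}
The classes of the simple objects of $\ha{\CC}_1$ are exactly the cluster monomials of $\ha{\CA}_1$.
\end{prop}

\begin{proof}
As in \S\ref{subsec:cluster}, $K_0(\ha{\CC}_1)$ is the polynomial ring in the classes of its fundamental modules, and these classes are cluster variables of $\ha{\CA}_1$. Conversely, a cluster monomial of $\ha{\CA}_1$ lies in the polynomial ring $K_0(\ha{\CC}^-)$ and in the fraction field of $K_0(\ha{\CC}_1)$. Hence it lies in $K_0(\ha{\CC}_1)$, and it is a simple class by Theorem~\ref{thm:main}.

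Let $L$ be a simple object of $\ha{\CC}_1$. In finite type the $g$-vector fan is complete, and so the cluster monomials span the cluster algebra once the frozen variables are inverted \cite[Theorem~0.3]{GHKK}. Thus $F[L]=\sum n_ll$ for some frozen monomial $F$, where $l$ runs over cluster monomials. We have $n_l\ge0$, since the $l$ are distinct simple classes. For the same reason, the Laurent expansions of all simple classes in the initial seed have nonnegative coefficients.

Let $f$ be a frozen variable, and $\nu_f$ the order of vanishing along $f=0$ in these expansions. In each exchange relation, $f$ occurs in at most one of the two monomials. So, by induction and positivity, $\nu_f$ vanishes on all the cluster variables other than $f$. Hence $\nu_f([L])\ge0$, and positivity gives $\nu_f(l)\ge\nu_f(F)$ whenever $n_l>0$. Therefore $[L]=\sum n_l\,(l/F)$ is a sum of cluster monomials. As $L$ is simple, this sum has a single term.
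\end{proof}

\subsection{Comments.}

The smallest example shows the role of the characteristic. Take Case~(a) with $n=2$, and denote the orbits $\{1,3\}$ and $\{2\}$ by $1$ and $2$. The $\Fg$-module $L(Y_{2,1})$ has dimension $6$, and $\omega$ interchanges two of its monomials. Its image under $\Phi$ has dimension $4$, with $q$-character
\[
Y_{2,1}+Y_{1,q}Y_{2,q^2}^{-1}+Y_{2,q^2}Y_{1,q^3}^{-1}+Y_{2,q^4}^{-1}.
\]
For the corresponding $\ha{\Fg}$-module over $\BK$, the last two terms involve $Y_{2,-q^2}$ and $Y_{2,-q^4}^{-1}$ instead. They match the invariant monomials of $L(Y_{2,1})$ only when $-1=1$.

In general, $\ha{\CC}$ is reached from two simply-laced algebras. One route is reduction modulo $p$ from type $X_N^{(p)}$, which realizes the folding of $q$-characters of type $X_N$ studied in \cite{FHR}. The other is the functor $\Phi$ from $\Fg$, which realizes the passage to fixed points of \cite{NS}. Theorem~\ref{thm:KR} says that the two routes agree on KR modules.

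We have not treated Case~(b) of \cite{NS}, in which an orbit contains adjacent vertices, nor the quantization of $\ha{\CK}$. We also do not know whether $\Phi(L(\ti{m}))$ is simple for every dominant monomial $m$.

\end{document}
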